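\documentclass{amsart}
\usepackage{amssymb}

\newcommand\CC{{\mathbb C}}
\newcommand\DD{{\mathbb D}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\G{\Gamma}
\newcommand\Fcal{{\mathcal F}}
\newcommand\Kcal{{\mathcal K}}
\newcommand\Ocal{{\mathcal O}}
\newcommand\bb{{bb}}
\newcommand\bs{\backslash}
\newcommand\cd{\operatorname{cd}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Orth{\operatorname{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Cohomological dimension of moduli of K3 surfaces]
{The cohomological dimension of the moduli spaces of polarized K3 surfaces}
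\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the coherent cohomological dimension of an arrangement complement in
an arithmetic quotient of a type IV domain in terms of its cusps. We deduce
that the moduli space of smooth K3 surfaces with a primitive ample class of
degree $2d$ has cohomological dimension $17$ for $d\ge 24000$ and that it is
affine only for $d=1$. A similar result is obtained for manifolds of
$K3^{[m]}$-type.
\end{abstract}
\maketitle

\section*{Introduction}
Our aim is to measure how far the moduli space $\Kcal_{2d}$ of smooth complex
K3 surfaces with a primitive ample class of degree $2d$ is from being affine.
The measure we use is the \emph{cohomological dimension}: the largest degree in
which some coherent sheaf has cohomology. It is zero for an affine variety and
equals the dimension for a projective one. For the moduli spaces of curves it
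is the subject of well-known conjectures, for which we refer to \cite{rv}. The
spaces $\Kcal_{2d}$ all have dimension $19$, but they do not behave alike.
The space $\Kcal_2$ is affine, by the work of Borcherds, Katzarkov, Pantev and
Shepherd-Barron \cite{bkps}, whereas Debarre and Macr\`\i\ \cite{dm} found
complete curves in $\Kcal_{2d}$ for every $d\ge 62$. For large $d$ this places
the cohomological dimension somewhere between $1$ and $18$. We prove that
\[
17-\frac{154.5}{\sqrt d}\le \cd \Kcal_{2d}\le 17
\]
for all $d$, so that \emph{$\cd\Kcal_{2d}=17$ whenever $d\ge 24000$}. We also
show that $\Kcal_{2d}$ is never affine for $d\ge 2$ and that $\cd\Kcal_4=1$.
This falls short of a complete answer: for $3\le d<24000$ we only have bounds.

These are special cases of a statement about arrangements. Let $X$ be an
arithmetic quotient of a type IV domain of dimension $n$ whose Baily-Borel
boundary contains a curve, and let $X^\circ\subset X$ be the complement of
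finitely many Heegner divisors. A boundary curve comes from an isotropic plane
$J$. The normals of the removed hyperplanes that contain $J$ span a subspace of
$J^\perp/J$, whose dimension we denote by $r(J)$. Theorem \ref{main} says that
\[
n-2-r(J)\le \cd X^\circ\le n-2.
\]
For the first inequality we find a modular subvariety of codimension $r(J)$
that approaches the boundary curve in a direction parallel to the removed
hyperplanes. For the second we construct a cusp form whose zero set consists of
modular varieties that again have a boundary curve, and use induction.

For K3 surfaces the numbers $r(J)$ are the ranks of the root systems of the
lattices in the genus of $E_8\oplus E_8\oplus\langle 2d\rangle$. The two bounds
therefore agree as soon as that genus has a member without roots, and Siegel's
formula provides one.

Let us say what is borrowed. Looijenga \cite{looij} showed that an arrangement
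which is the zero set of an automorphic form has $r(J)\in\{0,n-2\}$ for all
$J$. Our lower bound uses the same invariant. Detecting the failure of
affineness by a small boundary component is an old device, see for instance
\cite{am}. The upper bound is for $n=3$ a consequence of Igusa's description of
the divisor of the cusp form of weight ten \cite{igusa}, and for K3 surfaces it
implies the bound $17$ of van der Geer and Katsura \cite{gk} on the dimension
of a complete subvariety. Induction along the divisor of a Borcherds product is
familiar from arithmetic intersection theory \cite{hm}. Products with a
restricted divisor were constructed by Bruinier \cite{bruinier}, and the use of
convexity for Fourier coefficient functionals is taken from Bruinier and
M\"oller \cite{bm}.

\section{Cohomological dimension}

All varieties are quasi-projective over $\CC$. They may be reducible.

\begin{definition}
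The \emph{cohomological dimension} $\cd Y$ of a variety $Y$ is the least
integer $c\ge 0$ such that $H^q(Y,\Fcal)=0$ for all $q>c$ and all
quasi-coherent (equivalently, all coherent) sheaves $\Fcal$ on $Y$.
\end{definition}

By Serre's criterion, $Y$ is affine precisely when $\cd Y=0$. A covering of $Y$
by affine open subsets has at least $\cd Y+1$ members. The following facts are
standard.

\begin{lemma}\label{cd}
Let $Y$ be a variety.
\begin{enumerate}
\item[(i)] If $Y'\to Y$ is an affine morphism, then $\cd Y'\le\cd Y$. Equality
holds if the morphism is finite and surjective.
\item[(ii)] If $Z\subset Y$ is closed and $Y-Z$ is affine, then
$\cd Y\le \cd Z+1$.
\item[(iii)] If $Y$ is open and dense in an irreducible variety $\overline Y$
and $\overline Y-Y$ has an irreducible component of codimension $c$, then
$\cd Y\ge c-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The direct image under an affine morphism preserves the cohomology of a
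quasi-coherent sheaf. This gives the inequality in (i). The equality is
\cite[Prop.~1.1]{harts}.

In (ii) the inclusion $j:Y-Z\to Y$ is affine, so that $j_*j^*\Fcal$ has no
higher cohomology. The kernel and the cokernel of $\Fcal\to j_*j^*\Fcal$ are
supported on $Z$. They are direct limits of successive extensions of
$\Ocal_Z$-modules, and hence have no cohomology in degree $>\cd Z$. The two
long exact sequences give the assertion.

For (iii) we may assume $c\ge 2$. Let $C$ be the component in question. Choose
an affine open $W\subset \overline Y$ that meets $C$ and no other component of
$\overline Y-Y$. Then $H^{c-1}(W-C,\Ocal)\cong H^c_{C\cap W}(W,\Ocal)$. The
localization of this module at the generic point of $C$ is the top local
cohomology of a local ring of dimension $c$, which is nonzero. Now apply (i) to
the affine morphism $W-C=W\cap Y\to Y$.
\end{proof}

\section{Arrangements near a boundary curve}

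\subsection{Type IV quotients}\label{setup}
Let $V$ be a $\QQ$-vector space with a nondegenerate symmetric bilinear form of
signature $(2,n)$, $n\ge 2$. Let $\DD$ be one of the two components of
\[
\{[z]\in\PP(V_\CC) : (z,z)=0,\ (z,\bar z)>0\},
\]
let $\G\subset\Orth(V)$ be an arithmetic group that preserves $\DD$, and put
$X:=\G\bs\DD$. This variety has only quotient singularities, so that the
inclusion of the complement of a hypersurface in $X$ is an affine morphism.

We use the following from the theory of Baily and Borel \cite{bb}. There is a
normal projective compactification $X^\bb$ of $X$. Its boundary has a curve
$C_J$ for every $\G$-orbit of (totally) isotropic planes $J\subset V$ and a
point for every $\G$-orbit of isotropic lines. The closure of $C_J$ is obtained
by adding the points defined by the lines in $J$. If $n\ge 3$, then a nonzero
holomorphic automorphic form that has a zero is of positive weight, and a power
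of it is a section of an ample line bundle on $X^\bb$.

A subspace $V'\subset V$ of signature $(2,n')$, $n'\ge 2$, determines a domain
$\DD'=\DD\cap\PP(V'_\CC)$ on which the $\G$-stabilizer of $V'$ acts through an
arithmetic group. We denote the quotient by $X(V')$. The natural morphism
$X(V')\to X$ is finite. It extends to a finite morphism of Baily-Borel
compactifications, which maps the stratum of an isotropic subspace of $V'$ onto
the stratum of the same subspace of $V$. In particular, \emph{the closure of
the image of $X(V')$ contains $C_J$ if $V'$ contains a $\G$-translate of $J$,
and is disjoint from $C_J$ otherwise.}

For $v\in V$ we put $\DD_v:=\{[z]\in\DD : (z,v)=0\}$. The orthogonal complement
of a positive plane in $V_\RR$ is negative definite. So if $v\neq 0$, then
$\DD_v$ is nonempty if and only if $(v,v)<0$.

\begin{definition}
An \emph{arrangement} is given by a finite union $R\subset V$ of $\G$-orbits of
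vectors of negative norm. Its \emph{complement} is the Zariski open subset
\[
X^\circ:=\G\bs\big(\DD-\textstyle\bigcup_{v\in R}\DD_v\big)
\]
of $X$. Its \emph{rank at an isotropic plane} $J\subset V$ is the dimension
$r(J)$ of the subspace of $J^\perp/J$ spanned by the image of $R\cap J^\perp$.
\end{definition}

Since $J^\perp/J$ is negative definite of dimension $n-2$, we have
$0\le r(J)\le n-2$.

\begin{example}[Polarized K3 surfaces]\label{ex:k3}
Write $U$ for the even unimodular lattice of signature $(1,1)$ and put
\[
M_d:=E_8\oplus E_8\oplus\langle 2d\rangle,\qquad
\Lambda_d:=U\oplus U\oplus M_d(-1).
\]
Take $V=\Lambda_d\otimes\QQ$, so that $n=19$. Let $\G$ be the group of
isometries of $\Lambda_d$ that preserve $\DD$ and act trivially on
$\Lambda_d^*/\Lambda_d$, and let $R$ be the set of vectors of norm $-2$ in
$\Lambda_d$. The Torelli theorem and the surjectivity of the period map
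identify $X^\circ$ with $\Kcal_{2d}$ (see \cite[Ch.~6]{huy}).

The lattice $\Lambda_d$ is unique in its genus \cite[Cor.~1.13.3]{nik}. So for
every lattice $M$ in the genus of $M_d$ we have
$\Lambda_d\cong U\oplus U\oplus M(-1)$. If $J$ is spanned by an isotropic
vector of each summand $U$, then $r(J)$ is the rank of the root system of $M$,
that is, of its set of vectors of norm $2$.
\end{example}

\subsection{A modular subvariety parallel to the arrangement}

\begin{lemma}\label{parallel}
Every isotropic plane $J$ is contained in a subspace $V'\subset V$ of signature
$(2,n-r(J))$ whose domain $\DD'$ is disjoint from $\DD_v$ for all
$v\in R\cap J^\perp$.
\end{lemma}
\begin{proof}
The set $R$ lies in a lattice $\Lambda\subset V$ and its members have only
finitely many norms. As $J^\perp/J$ is definite, the image $\bar R$ of
$R\cap J^\perp$ in $J^\perp/J$ is a finite set of nonzero vectors. Let $N$ be
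its span. The linear lifts $\sigma:N\to J^\perp$ of the inclusion
$N\subset J^\perp/J$ form an affine space over $\operatorname{Hom}(N,J)$. For
$\bar v\in\bar R$, evaluation at $\bar v$ maps this space onto a coset of $J$.
Hence the condition $\sigma(\bar v)\in\Lambda$ defines a closed nowhere dense
subset of its real points. So there is a rational $\sigma$ with
$\sigma(\bar v)\notin\Lambda$ for all $\bar v\in\bar R$.

The space $\sigma(N)$ is negative definite of dimension $r(J)$ and is
orthogonal to $J$. Let $V'$ be its orthogonal complement. If
$v\in R\cap J^\perp$, then $e:=v-\sigma(\bar v)$ is a nonzero vector in $J$,
and $v$ and $e$ define the same linear form on $V'$. Since $e$ is isotropic, we
have $\DD'\cap\DD_v=\DD'\cap\DD_e=\emptyset$.
\end{proof}

\begin{proposition}\label{lower}
For every isotropic plane $J\subset V$ we have $\cd X^\circ\ge n-2-r(J)$.
\end{proposition}
\begin{proof}
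Put $n':=n-r(J)$. We may assume that $n'\ge 3$. Take $V'$ as in Lemma
\ref{parallel} and let $Y\subset X(V')$ be the preimage of $X^\circ$.

Suppose that $v\in R$ is such that $\DD_v$ meets $\DD'$, and let $v'$ be its
orthogonal projection in $V'$. By the lemma $v\notin J^\perp$, and since
$J\subset V'$ it follows that $v'\notin J^\perp$. In particular $v'\neq 0$. So
$v'$ has negative norm and its orthogonal complement $H$ in $V'$ is a
hyperplane of signature $(2,n'-1)$ that does not contain $J$. The hyperplanes
$H$ so obtained are permuted by the $\G$-stabilizer of $V'$. The Zariski closed
set $X(V')-Y$ is the union of the images of the $X(H)$, and hence of finitely
many of them. By Subsection \ref{setup} its closure in $X(V')^\bb$ is disjoint
from the boundary curve defined by $J$.

The closure of that curve is therefore an irreducible component of
$X(V')^\bb-Y$. It has codimension $n'-1$, so that $\cd Y\ge n'-2$ by Lemma
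\ref{cd}(iii). As $Y\to X^\circ$ is finite, we have $\cd X^\circ\ge\cd Y$.
\end{proof}

\section{Automorphic forms with split zero set}

We say that a subspace of $V$ of signature $(2,n')$ is \emph{split} if it
contains an isotropic plane. This is automatic for $n'\ge 5$, but not for
smaller $n'$. Our induction has to run down to $n'=2$, and so we need the
following.

\begin{proposition}\label{split}
Suppose that $V$ is split and $n\ge 3$. Then there are finitely many split
hyperplanes $H_i\subset V$ such that the complement in $X$ of the images of the
$X(H_i)$ is affine.
\end{proposition}

The proof occupies the next two subsections.

\subsection{Borcherds products}\label{products}
We may write $V=\Lambda\otimes\QQ$ with $\Lambda=U\oplus U\oplus M(-1)$, where
$M$ is an even positive definite lattice of rank $n-2$. We put $s:=(n-2)/2$,
write $q(x)$ for half the (positive) norm of $x\in M^*$ and identify
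$\Lambda^*/\Lambda$ with $M^*/M$. An \emph{index} is a pair $(m,\mu)$ with
$\mu\in M^*/M$, $m\in q(\mu)+\ZZ$ and $m>0$. The theta series
\[
\theta_\mu(\tau)=\sum_{x\in\mu+M}e^{2\pi i q(x)\tau}
=\sum_{m\ge 0}b(m,\mu)e^{2\pi i m\tau}
\]
are the components of a modular form of weight $s$ for the Weil representation
$\rho$, a unitary representation of the metaplectic cover of $\SL_2(\ZZ)$ on
$\CC[M^*/M]$. We say that an index $(m,\mu)$ is \emph{represented} if
$b(m,\mu)>0$.

Let $S$ be the finite dimensional space of cusp forms of weight $s+2=1+n/2$ for
$\rho$, and denote the Fourier coefficients of $g\in S$ by $a_g(m,\mu)$. They
satisfy $a_g(m,\mu)=a_g(m,-\mu)$. By a theorem of McGraw \cite{mcgraw}, $S$ has
a basis of forms with rational coefficients. We need the following consequence
of \cite[Thm.~13.3]{bor1} and \cite[Thm.~3.1]{bor2}.

\begin{theorem}[Borcherds]\label{borcherds}
Let $c(m,\mu)=c(m,-\mu)$ be nonnegative rational numbers, almost all zero, such
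that $\sum c(m,\mu)a_g(m,\mu)=0$ for all $g\in S$. Then there is a holomorphic
automorphic form on $\DD$, relative to some arithmetic group, whose zero set is
the union of the $\DD_v$ with $v\in\mu+\Lambda$, $(v,v)=-2m$ and $c(m,\mu)>0$.
\end{theorem}

We want to apply this with $c$ supported on the represented indices. That is
made possible by the Rankin-Selberg method.

\begin{lemma}\label{landau}
If $g\in S$ is such that $a_g(m,\mu)$ is real and nonnegative for every
represented index, then $a_g(m,\mu)=0$ for every represented index.
\end{lemma}
\begin{proof}
Write $\tau=x+iy$ and put
$\phi(\tau):=y^{s+1}\sum_\mu g_\mu(\tau)\overline{\theta_\mu(\tau)}$. This
function decreases exponentially as $y\to\infty$. Since $\rho$ is unitary, we
have
\[
\phi(\gamma\tau)=\frac{(c\tau+d)^2}{|c\tau+d|^2}\,\phi(\tau)
\]
for every $\gamma\in\SL_2(\ZZ)$ with bottom row $(c,d)$. Consider the series
\[
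G(\tau,w):=\frac12\sum_{(c,d)\in\ZZ^2-\{0\}}
\frac{(c\tau+d)^2\,y^w}{|c\tau+d|^{2w+2}}\qquad (\operatorname{Re}w>1).
\]
This is an Epstein zeta function with a harmonic coefficient of degree two. So
$\pi^{-w-1}\G(w+1)G(\tau,w)$ is the Mellin transform of a theta series that
decreases exponentially at both ends. It follows that $G(\tau,w)$ extends to an
entire function of $w$. On the standard fundamental domain $\Omega$ of
$\SL_2(\ZZ)$ it grows at most polynomially in $y$, locally uniformly in $w$.
Hence
\[
I(w):=\int_\Omega \phi(\tau)G(\tau,w)\,\frac{dx\,dy}{y^2}
\]
is entire. For large $\operatorname{Re}w$ we may unfold the integral:
\[
I(w)=\zeta(2w)\int_0^\infty\!\!\int_0^1\phi(\tau)\,y^{w-2}\,dx\,dy
=\frac{\G(w+s)}{(4\pi)^{w+s}}
\sum_{l\ge 1}\sum_{(m,\mu)}\frac{a_g(m,\mu)b(m,\mu)}{m^{s}}\,(l^2m)^{-w}.
\]
So the double sum is a Dirichlet series with nonnegative coefficients that has
an entire continuation. By Landau's theorem it converges for every $w$. But at
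$w=0$ each of its terms occurs for infinitely many $l$. Hence all the products
$a_g(m,\mu)b(m,\mu)$ are zero.
\end{proof}

\begin{lemma}\label{oneplane}
Let $J_0\subset V$ be spanned by an isotropic vector of each summand $U$. There
is a holomorphic automorphic form $F_0$, relative to some arithmetic group,
whose zero set is a union of sections of $\DD$ by split hyperplanes, one of
which contains $J_0$.
\end{lemma}
\begin{proof}
Let $S_\RR\subset S$ be the space of forms with real coefficients. Every
represented index $\iota$ defines a rational linear form
$\ell_\iota:g\mapsto a_g(\iota)$ on $S_\RR$. The convex cone generated by the
$\ell_\iota$ is equal to their linear span. For otherwise it would lie in a
closed half space of that span, and this would give a $g\in S_\RR$ with
$\ell_\iota(g)\ge 0$ for all $\iota$ and $\ell_\iota(g)>0$ for some $\iota$,
contrary to Lemma \ref{landau}.

Choose a nonzero $x_0\in M$ and put $\iota_0:=(q(x_0),0)$. Then
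$-\ell_{\iota_0}$ lies in our cone. So there is a finite relation
$\sum c(\iota)\ell_\iota=0$ among represented indices with all $c(\iota)\ge 0$
and $c(\iota_0)\ge 1$. As the $\ell_\iota$ are rational, we can take the
$c(\iota)$ rational, and by averaging we make them invariant under
$\mu\mapsto-\mu$. Let $F_0$ be the form given by Theorem \ref{borcherds}.

If $v$ is one of the vectors that describe its zero set, then $v$ has the same
norm as a vector $x\in M(-1)\otimes\QQ$. By Witt's theorem $v^\perp$ is
isometric to $x^\perp$. The latter contains $U\oplus U$, and so $v^\perp$ is
split. Finally, $F_0$ vanishes on $\DD_{x_0}$ and $x_0^\perp\supset J_0$.
\end{proof}

\subsection{Passing to a cusp form}

\begin{proof}[Proof of \ref{split}]
Let $J_1,\dots,J_k$ represent the $\G$-orbits of isotropic planes. By Witt's
theorem there exist $\gamma_i\in\Orth(V)$ with $\gamma_iJ_0=J_i$. We can assume
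that $\gamma_i$ preserves $\DD$, because the isometry that is $-1$ on one
summand $U$ and $1$ on its orthogonal complement preserves $J_0$ and
interchanges $\DD$ and its complex conjugate. The product of the forms
$F_0\circ\gamma_i^{-1}$ is automorphic for a subgroup of finite index of $\G$.
By multiplying its translates over a system of coset representatives we get a
$\G$-automorphic form $F$.

The zero set of $F$ in $X$ is the union of the images of finitely many $X(H_i)$
with $H_i$ split, and every isotropic plane lies in a $\G$-translate of some
$H_i$. After replacing $F$ by a power, we may regard it as a section of an
ample line bundle on $X^\bb$. By Subsection \ref{setup} this section vanishes
on every boundary curve. Since $V$ is split, every isotropic line lies in an
isotropic plane, and so it vanishes on the whole boundary. The locus in $X^\bb$
where it is nonzero is affine, and we have just seen that it is the complement
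in $X$ of the images of the $X(H_i)$.
\end{proof}

\subsection{The two bounds}

\begin{theorem}\label{main}
Let $V$ be split of signature $(2,n)$ and let $X^\circ\subset X$ be the
complement of an arrangement. Then for every isotropic plane $J\subset V$,
\[
n-2-r(J)\le\cd X^\circ\le n-2.
\]
In particular, $\cd X^\circ=n-2$ if some isotropic plane is contained in no
hyperplane of the arrangement. If $X^\circ$ is affine, then $r(J)=n-2$ for all
$J$.
\end{theorem}
\begin{proof}
The first inequality is Proposition \ref{lower}. The inclusion
$X^\circ\subset X$ is an affine morphism, so for the second it suffices to show
that $\cd X\le n-2$. We do this by induction on $n$.

If $n=2$, then $V\cong(U\oplus U)\otimes\QQ$, the domain $\DD$ is a product of
two upper half planes, and $\G$ is commensurable with the image of
$\SL_2(\ZZ)\times\SL_2(\ZZ)$. So $X$ and $\CC^2$ have a common finite cover and
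$X$ is affine by Lemma \ref{cd}(i).

If $n\ge 3$, let $Z\subset X$ be the union of the images of the $X(H_i)$ of
Proposition \ref{split}. The disjoint union of the $X(H_i)$ is finite and
surjective over $Z$. Hence $\cd Z\le n-3$ by induction and Lemma \ref{cd}(i).
As $X-Z$ is affine, Lemma \ref{cd}(ii) gives $\cd X\le n-2$.
\end{proof}

\section{Some applications}

To use Theorem \ref{main} we must find isotropic planes at which the
arrangement has small rank. In the cases below this amounts to finding a
definite lattice with few short vectors in a given genus.

\subsection{Short vectors in a genus}

\begin{lemma}\label{siegel}
Let $P$ be an even positive definite lattice, and denote the rank and the
determinant of $M_0:=E_8\oplus E_8\oplus P$ by $k$ and $\Delta$. Give each
class $M$ in the genus of $M_0$ the weight $|\Orth(M)|^{-1}$. Then for every
integer $t>0$ the weighted average of the number of vectors of norm $2t$ in $M$
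is at most
\[
\frac{\zeta(7)}{\zeta(8)}\cdot
\frac{(2\pi)^{k/2}\,t^{k/2-1}}{\G(k/2)\sqrt{\Delta}}.
\]
\end{lemma}
\begin{proof}
By Siegel's formula \cite{siegel} the average is the second factor times
$\prod_p\alpha_p$, where
\[
\alpha_p=\lim_{a\to\infty}p^{-a(k-1)}\,
\#\{x\in M_0/p^aM_0 : q(x)\equiv t \bmod p^a\}.
\]
Over $\ZZ_p$ the lattice $E_8\oplus E_8$ is a sum of eight copies of $U$, so
that its quadratic form is $\sum_{i=1}^8x_iy_i$. If $\chi$ is a character of
$\ZZ/p^a$ of order $p^j$, then the mean value of $\chi(\sum x_iy_i)$ is
$p^{-8j}$. There are $\varphi(p^j)$ such characters, where $\varphi$ is Euler's
function. By Fourier inversion, the form takes any given value modulo $p^a$ at
most
\[
p^{15a}\sum_{j\ge0}\varphi(p^j)p^{-8j}=p^{15a}\,\frac{1-p^{-8}}{1-p^{-7}}
\]
times. Summing over the $p^{a(k-16)}$ elements of $P/p^aP$, we find that
$\alpha_p\le(1-p^{-8})/(1-p^{-7})$.
\end{proof}

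\subsection{The moduli spaces of polarized K3 surfaces}
Let $r_d$ be the least rank of the root system of a lattice in the genus of
$M_d=E_8\oplus E_8\oplus\langle 2d\rangle$.

\begin{theorem}\label{k3}
For every $d\ge 1$ we have $17-r_d\le\cd\Kcal_{2d}\le 17$ and
$r_d\le 154.5/\sqrt d$. In particular, $\cd\Kcal_{2d}=17$ for $d\ge 24000$.
For no $d\ge 2$ is $\Kcal_{2d}$ affine.
\end{theorem}
\begin{proof}
The first assertion is Theorem \ref{main}, applied to Example \ref{ex:k3}. Next
use Lemma \ref{siegel} with $k=17$, $\Delta=2d$ and $t=1$. We have
$\G(17/2)=2027025\sqrt\pi/2^8$ and $\zeta(7)/\zeta(8)<1.005$. So the average
number of roots is at most
\[
1.005\cdot\frac{2^{16}\pi^8}{2027025\,\sqrt d}
<\frac{1.005\cdot 307}{\sqrt d}<\frac{309}{\sqrt d}.
\]
Some lattice in the genus has no more roots than this, and the rank of a root
system is at most half the number of its roots. This gives the bound on $r_d$.
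It is less than $1$ for $d\ge 24000$, because $154.5^2<24000$. Finally, if
$d\ge 2$, then all roots of $M_d$ itself lie in $E_8\oplus E_8$. So $r_d\le 16$
and $\cd\Kcal_{2d}\ge 1$.
\end{proof}

So in large degree it takes at least $18$ affine open subsets to cover
$\Kcal_{2d}$.

\subsection{Degrees two and four}
The lower bound $17-r_d$ is also sharp in the two smallest degrees. To see this
we use the construction of \cite[Thm.~1.2]{bkps}. Let $L$ be the even
unimodular lattice of signature $(2,26)$, whose vectors of norm $-2$ we call
roots, and let $\Lambda'\subset L$ be a primitive sublattice of signature
$(2,n')$, $n'\ge 5$. Then the domain $\DD'$ of $\Lambda'$ carries a holomorphic
automorphic form of positive weight whose zero set is cut out by the roots of
$L$ that are not orthogonal to $\Lambda'$. Let $K$ be the orthogonal complement
of $\Lambda'$, with the sign of its form changed. The component in $K^*$ of a
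root that contributes to the zero set has norm $<2$. If this component is zero,
then the root lies in $\Lambda'$. Otherwise we call the root \emph{extraneous}.

If $K$ has a root, then the form vanishes on the Baily-Borel boundary, so that
the complement of its zero set is affine. Indeed, for an isotropic plane $J$ of
$\Lambda'$, the lattice $(J^\perp\cap L)/(J\cap L)$ is then a Niemeier lattice
with a root. Its roots therefore span it over $\QQ$, and so one of them defines
a hyperplane section of $\DD'$ whose closure contains $C_J$.

Embed $\Lambda_d$ in $L$ by means of a primitive vector of norm $2d$ in $E_8$.
For $d=1$ we have $K=E_7$. The component in $\Lambda_1^*$ of an extraneous root
has norm $-\frac12$, so that its double is a root of $\Lambda_1$. This is the
argument of \cite{bkps} which shows that $\Kcal_2$ is affine.

\begin{proposition}
The moduli space $\Kcal_4$ has cohomological dimension one.
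\end{proposition}
\begin{proof}
Now $K=D_7$. Let $Z\subset\Kcal_4$ be the hypersurface defined by the
extraneous roots. Then $\Kcal_4-Z$ is affine. By Theorem \ref{k3} and Lemma
\ref{cd} it suffices to show, for every extraneous root $\delta$, that the
preimage $Y$ of $\Kcal_4$ in an arithmetic quotient of the domain of
$\Lambda':=\Lambda_2\cap\delta^\perp$ is affine.

The lattice $D_7+\ZZ\delta$ is an irreducible root lattice of rank $8$ that
contains $D_7$. So it is of type $D_8$ or $E_8$, and the same is true of its
saturation $K'$, which is the orthogonal complement of $\Lambda'$. If $K'=E_8$,
then no root is extraneous for $\Lambda'$. If $K'=D_8$, realize it in the usual
way inside the lattice with orthonormal basis $e_1,\dots,e_8$, with $D_7$
orthogonal to $e_8$. The nonzero vectors of norm $<2$ in $D_8^*$ are the
$\pm e_i$. So a root that is extraneous for $\Lambda'$ has the form $w\pm e_i$
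with $w$ orthogonal to $D_8$. As $e_8\mp e_i\in D_8$, the vector $w+e_8$ is a
root of $L$ as well. It is orthogonal to $D_7$, so it lies in $\Lambda_2$, and
it defines the same hyperplane section of the domain of $\Lambda'$.

In both cases the form attached to $\Lambda'$ has no zero on $Y$. So $Y$ is
empty or is the complement of a hypersurface in an affine variety with quotient
singularities. Hence it is affine.
\end{proof}

\begin{question}
Is $\cd\Kcal_{2d}=17-r_d$ for every $d$? We have shown this for $d\le 2$ and
whenever $r_d=0$.
\end{question}

\subsection{Hyperk\"ahler manifolds}
Fix $m\ge 2$ and consider a connected component of the moduli space of
manifolds of $K3^{[m]}$-type with a primitive ample class $h$ of
Beauville-Bogomolov square $2d$ and divisibility one. The orthogonal complement
of $h$ is $U\oplus U\oplus M_0(-1)$, where
\[
M_0=E_8\oplus E_8\oplus\langle 2m-2\rangle\oplus\langle 2d\rangle .
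\]
By the Torelli theorem of Verbitsky and Markman, the period map identifies the
component with the complement of an arrangement in a type IV quotient of
dimension $20$. The arrangement is given by the primitive classes orthogonal to
$h$ that define a wall (see \cite{debarre} for an account). The norms of these
classes are bounded below by a constant $-2T$ that depends on $m$ only
\cite{av}.

\begin{corollary}
For fixed $m$ and sufficiently large $d$, every such component has
cohomological dimension $18$.
\end{corollary}
\begin{proof}
By Lemma \ref{siegel} the average number of nonzero vectors of norm $\le 2T$
over the genus of $M_0$ tends to zero as $d\to\infty$. So for large $d$ some
lattice $M$ in this genus has none. As in Example \ref{ex:k3}, we have
$h^\perp\cong U\oplus U\oplus M(-1)$, and this gives an isotropic plane $J$
with $r(J)=0$. Now apply Theorem \ref{main}.
\end{proof}

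\end{document}
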